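\documentclass[12pt]{article}

\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{conj}{Conjecture}
\newenvironment{pf}[1][Proof]{\noindent{\bf #1.} }{\hfill$\square$\bigskip}
\def\Cyc{\mathrm{Cyc}}
\def\Tor{\mathrm{Tor}}
\def\tr{\mathrm{tr}}
\def\FP{\mathrm{FP}_\infty}
\def\CalK{{\mathcal{K}}}

\begin{document}
\title{\bf Finite Resolutions in Symmetric Homology and the Specht Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that, in characteristic zero, every finitely generated contravariant functor on
$\Delta S$ of at most exponential growth is Noetherian and has a resolution by finitely
generated projectives. Consequently the identities of any variety of associative algebras
have finitely many generating syzygies in each homological degree. Degree one is Kemer's
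solution of the Specht problem, which we obtain along the way. As an application, the
cohomology of the Ault--Fiedorowicz complexes $Sym^{(p)}_*$ in each fixed codegree, taken
over all $p$, is finitely presented under substitution.
\end{abstract}

The symmetric homology of an algebra $A$ is
$HS_*(A)=\Tor^{\Delta S}_*(\underline{k},B^{sym}A)$. It can be computed in each degree from
a finite amount of data, because the constant functor $\underline{k}$ has a resolution by
finitely generated projectives. Ault and Fiedorowicz \cite{AF} deduced this from a
connectivity theorem of Vre\'cica and \v{Z}ivaljevi\'c \cite{VZ}. The functor
$\underline{k}$ is the multilinear part of the free commutative algebra. We show that such a
resolution still exists when commutativity is replaced by any polynomial identity.
Throughout, $k$ is a field of characteristic zero.

\bigskip

{\bf Definition 1} We regard $\Delta S$ as the category of nonempty finite sets and maps
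with totally ordered fibers. Thus a morphism $X'\to X$ assigns to each $x\in X$ a word $w_x$
in the letters $X'$, each letter being used exactly once altogether. A contravariant functor
$M:\Delta S^{op}\to k\mbox{-modules}$ is a family of vector spaces on which the substitutions
$x\mapsto w_x$ act. The standard projective functors are $P_m=k[\hom_{\Delta S}(-,[m])]$.

\bigskip

{\bf Definition 2} The functor $M$ has {\it exponential growth\/} if there is a constant $C$
with $\dim M(X)\le C^{|X|+1}$ for all $X$. It is {\it of type $\FP$\/} if it has a resolution
by finitely generated projectives.

\begin{theorem}\label{main}
Every finitely generated contravariant functor on $\Delta S$ of exponential growth is
Noetherian and of type $\FP$. The same holds on the subcategory of epimorphisms of $\Delta S$.
\end{theorem}

The main examples come from polynomial identities. Recall that a {\it T-ideal\/} is an ideal
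of the free associative algebra which is stable under all endomorphisms. In characteristic
zero it is determined by its multilinear elements, and we identify it with them. The
multilinear part of the free unital algebra is $P_0$, so a T-ideal $I$ of this algebra is a
subfunctor of $P_0$.

\bigskip

{\bf Definition 3} The {\it symmetric homology of $A$ relative to $I$\/} is
$$HS^I_*(A)=\Tor^{\Delta S}_*(P_0/I,\,B^{sym}A),$$
where $B^{sym}A$ is the covariant functor $X\mapsto A^{\otimes X}$ of \cite{AF}.

\bigskip

The group $HS^I_0(A)$ is the largest quotient of $A$ satisfying the identities $I$. When $I$
is generated by $xy-yx$ we recover $HS_*(A)$.

\begin{cor}\label{specht}
For every T-ideal $I$ there is an exact sequence
$$\dots\longrightarrow F_2\longrightarrow F_1\longrightarrow P_0\longrightarrow P_0/I
\longrightarrow 0$$
in which each $F_i$ is a finite direct sum of functors $P_m$. Hence $HS^I_*(A)$ is the
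homology of a complex, natural in $A$, whose terms are finite sums of tensor powers of $A$.
In particular $HS^I_i(A)$ is finite dimensional whenever $A$ is.
\end{cor}

The existence of $F_1$ says that $I$ is finitely based. This is Kemer's solution of the Specht
problem \cite{Kemer}. The existence of $F_2$ says that all linear relations among the
consequences of a basis follow from finitely many, and so on. Our proof uses neither Kemer's
finite basis theorem nor his representability theorem.

Several other cases of the Noetherian property were known. Shchigolev \cite{Sh} proved the
finite basis theorem for T-spaces, which says that $P_0$ is Noetherian. Sam and Snowden
\cite{SS} treated contravariant functors on finite sets and surjections, which is the
commutative case; see also \cite{FKK}. As far as we know, the Noetherian property in the
generality of Theorem \ref{main} and the finiteness of the higher syzygies of an arbitrary
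T-ideal are new. For $\underline{k}$ itself the result of \cite{AF,VZ} is stronger than ours,
since it is effective and holds over any ring. Berest and Ramadoss \cite{BR1,BR2} have
developed the relation of $HS_*$ to representation homology, and have proved the conjecture of
\cite{AF} on polynomial algebras.

\bigskip

Our second result concerns the complexes $Sym^{(p)}_*$ of \cite{AF}, which we take with
coefficients in $k$. A basis element of $Sym^{(p)}_{p+1-r}$ is a set of $r$ nonempty words
which together use each of $p+1$ letters once. We call $r$ the {\it codegree\/}. Let $L$ be
the multilinear part of the free nonunital associative algebra, regarded as a Lie algebra
under the commutator. The complex dual to $Sym^{(p)}_*$ is the part of the
Chevalley--Eilenberg complex $\Lambda^*L$ on $p+1$ letters, twisted by the sign
representation. Thus
$$H^{p+1-r}(Sym^{(p)}_*)\cong H_r(L)([p])\otimes\mathrm{sgn}.$$
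Substitution of nonempty words for letters makes $H_r(L)$ a contravariant functor on the
epimorphisms of $\Delta S$. It need not have exponential growth: $H_1(L)([p])$ has dimension
$p!$.

\begin{theorem}\label{sym}
For every $r$, the functor $H_r(L)$ is Noetherian and of type $\FP$. In particular there are
finitely many cocycles whose substitution instances span $H^{p+1-r}(Sym^{(p)}_*)$ for all $p$,
and all relations among these instances follow from finitely many.
\end{theorem}

Ault and Fiedorowicz asked for generators and relations for the homology of these complexes
under their product $\boxtimes$, and found new generators for $p=4,5,6,7$. Theorem \ref{sym}
does not describe that product. It shows that finite presentations exist in each codegree if
substitution is used instead. The homology of $L$ also appears in the work of Feigin and
Shoikhet \cite{FS}.

\bigskip

{\bf Remark} The proof of Theorem \ref{main} combines two ideas from the literature. We sort
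the variables by their first occurrence in a tensor factor, as Sam and Snowden do with ordered
surjections. We multiply central polynomials by traces and pass to finitely generated
superalgebras, as Razmyslov and Kemer do. We use the following classical results.

\begin{itemize}
\item[(A)] If $I\ne0$ is a T-ideal, then the multilinear part of the quotient has exponential
growth \cite{Regev}. There is an $h$ such that its irreducible constituents all lie in the
hook $\lambda_{h+1}\le h$ \cite{AR}. The Schur functor of a partition in this hook is nonzero
on a superspace of dimension $(h|h)$ \cite{BeR}.
\item[(B)] The primitive quotients of a PI algebra are central simple of bounded degree
(Kaplansky). The Jacobson radical of a finitely generated PI algebra is nilpotent (Razmyslov,
Kemer, Braun; see \cite{Braun}).
\item[(C)] For each $d$ there is a multilinear polynomial, alternating in $d^2$ of its
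variables, whose values on $M_d(k)$ are central and not all zero (Razmyslov; see
\cite[\S1.4]{Rowen}). The invariants of a tuple of $d\times d$ matrices are generated by
traces of words \cite{Procesi}.
\item[(D)] Let $J_1,J_2$ be ideals of the free algebra $k\langle W\rangle$. Send a word $u$ to
$\sum_{u=u'xu''}u'\otimes x\otimes u''$ in
$k\langle W\rangle/J_1\otimes W\otimes k\langle W\rangle/J_2$. The kernel of this map on
$J_1\cap J_2$ is $J_1J_2$ \cite{Lewin}.
\end{itemize}

\bigskip

From now on a {\it substitution\/} replaces letters by nonempty words. A {\it module\/} is a
contravariant functor on the epimorphisms of $\Delta S$, with the empty set added as an
object. T-ideals may be those of the nonunital free algebra. Modules have an exact tensor
product
$$(M\otimes N)(X)=\bigoplus_{X=A\sqcup B}M(A)\otimes N(B),$$
and $L^{\otimes m}$ is the projective module freely generated by one element in $m$ letters.
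Hence finite generation and type $\FP$ are preserved by $\otimes$, as is exponential growth. If
two terms of a short exact sequence are of type $\FP$, so is the third.

For a vector space $W$ we have the {\it evaluation\/}
$M(W)=\bigoplus_n M(\{1,\dots,n\})\otimes_{\Sigma_n}W^{\otimes n}$. It is exact in $M$ and
functorial for homomorphisms of the free nonunital algebras $k\langle W\rangle^+$. The same
holds for superspaces, with Koszul signs and parity preserving homomorphisms.

To carry out an induction we need a version of modules in which fewer substitutions are
allowed.

\bigskip

{\bf Definition 4} A {\it list\/} is a finite totally ordered set of {\it sorts\/}, each
declared even or odd. A {\it sorted set\/} is a finite set $X$ of letters, each having a sort.
We write $X_{\ge s}$ for the set of letters of sort at least $s$. A substitution is
{\it sorted\/} if each $w_x$ has the same parity as $x$ and consists of letters of sort at
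least that of $x$. A {\it sorted module\/} is a functor on sorted sets and sorted
substitutions.

\bigskip

Parity only restricts the substitutions; it introduces no signs. Tensor products are defined
as before. So is evaluation on a family of vector spaces $W=(W_s)$, one for each sort.

Suppose a sorted module has decompositions $M(X)=\bigoplus_{A\subset X}M(X;A)$ with the
following property: a substitution takes $M(X;A)$ into the sum of those $M(X';A')$ for which
$A'$ consists of letters of the words $w_x$, $x\in A$. We call this a {\it site\/}. For
instance, $A$ might be the set of letters in a specified tensor factor. The spaces
$M(X;\emptyset)$ form a submodule $M^\emptyset$.

Given a sort $s$, refine the list by replacing $s$ by two consecutive sorts $s'<s''$ of the
same parity as $s$. If $X$ is sorted by the refined list, let $\bar X=X\sqcup\{y\}$, where $y$
and the letters of sorts $s',s''$ are given the sort $s$. Put
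$$G(X)=\bigoplus_{A\subset X_{\ge s''}\cup\{y\}}M(\bar X;A),\qquad
G_0(X)=\bigoplus_{A\subset X_{\ge s''}}M(\bar X;A).$$
A sorted substitution for the refined list, extended by $y\mapsto y$, preserves $G$ and $G_0$.
So $M^s=G/G_0$ is a sorted module for the refined list. For a submodule $S\subset M$, let
$S^\emptyset=S\cap M^\emptyset$, and let $S^s\subset M^s$ be the image of $S\cap G$.

\begin{lemma}\label{site}
(a) $S^s$ is a submodule of $M^s$. It is also closed under the operators $y\mapsto wy$, where
$w$ is an even word in new letters of sort at least $s''$.\newline
(b) If $S_1\subset S_2$, $S_1^\emptyset=S_2^\emptyset$ and $S_1^s=S_2^s$ for all $s$, then
$S_1=S_2$.
\end{lemma}

\begin{pf}
(a) All the operators in question come from sorted substitutions for the original list, and
they preserve $G$ and $G_0$.

(b) Fix $X$ and order it totally, compatibly with the sorts. Filter $M(X)$ by the subspaces
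$G_y=\bigoplus_{A\subset\{x\ge y\}}M(X;A)$ for $y\in X$, ending with $M(X;\emptyset)$. If $y$
has sort $s$, give the other letters of sort $s$ the sort $s'$ or $s''$ according as they
precede or follow $y$. Then $G_y=G(X-y)$, and the next term of the filtration is $G_0(X-y)$.
So $S_1(X)$ and $S_2(X)$ have the same associated graded space.
\end{pf}

{\bf Definition 5} Let $J$ be a T-ideal of the free unital algebra, $j$ a sort, and $Y$ a
finite set of additional symbols, called {\it constants\/}. The sorted module $R(J,j,Y)$
assigns to $X$ the multilinear part of $k\langle X\sqcup Y\rangle/J$ if $X=X_{\ge j}$, and $0$
otherwise. Substitutions fix the constants. Let $I_d$ be the T-ideal of identities of
$M_d(k)$, and let $I_0$ be the unit ideal. A {\it standard module\/} is a tensor product
$$R(I_{d_1},j_1,Y_1)\otimes\dots\otimes R(I_{d_m},j_m,Y_m),\qquad d_i\ge1.$$
Its {\it weight\/} is the multiset $\{d_1,\dots,d_m\}$.

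\bigskip

We order weights by comparing multiplicities, starting with the largest entries. This is a
well-ordering. Replacing one entry by any finite number of smaller entries lowers the weight.
Note that $R(J,j,Y)$ pulls back to a module of the same form when the list is refined.

\begin{lemma}\label{powers}
Let $\omega$ be a weight and $d\ge1$. Suppose that, for all lists, every standard module whose
weight is $\omega$ with some copies of $d$ adjoined is Noetherian. If $N$ is standard of weight
$\omega$, then every module
$$N\otimes R(I_d^{f_1},j_1,\emptyset)\otimes\dots\otimes R(I_d^{f_l},j_l,\emptyset)$$
is Noetherian.
\end{lemma}

\begin{pf}
We use induction on $\sum(f_i-1)$, for all lists and all $l$ at once. Suppose $f=f_i>1$, and
put $j=j_i$. By (D), $R(I_d^f,j,\emptyset)$ embeds in $R(I_d^{f-1},j,\emptyset)\oplus\Omega$.
Here $\Omega$ is spanned by the multilinear expressions $u'\otimes x\otimes u''$, with $u'$
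taken modulo $I_d$ and $u''$ modulo $I_d^{f-1}$, and substitutions act on the middle letter by
the Leibniz rule. The first summand is handled by induction.

Let $M$ be the tensor product of $\Omega$ with the remaining factors. The middle letter defines
a site on $M$, with $A=\{x\}$. We have $M^\emptyset=0$. Each nonzero $M^s$ is obtained by
replacing $\Omega$ with $R(I_d,j,\emptyset)\otimes R(I_d^{f-1},j,\emptyset)$ and refining the
list. It is Noetherian by induction, so $M$ is Noetherian by Lemma \ref{site}.
\end{pf}

\begin{prop}\label{standard}
Every standard module is Noetherian.
\end{prop}

\begin{pf}
We use induction on the weight, for all lists at once. The empty tensor product is one
dimensional. Let $M$ be as in Definition 5, with $m\ge1$.

{\it Step 1: marking the factors.} Apply Lemma \ref{site} to the site given by the $i$-th
factor. The module $M^\emptyset$ is a finite sum of standard modules of smaller weight. Each
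nonzero $M^s$ is standard of the same weight as $M$, and its $i$-th factor is
$R(I_{d_i},s'',Y_i\sqcup\{y\})$. The submodules $S^s$ are closed under $y\mapsto wy$, for even
words $w$ in the sorts allowed in that factor. This property survives when we apply the lemma
to another factor, because these operators add letters only to the $i$-th factor.

After treating each factor in turn, we may therefore assume that every $Y_i$ contains a
distinguished constant $y_i$. We need only consider an ascending chain
$S_1\subset S_2\subset\cdots$ of submodules which are closed under $y_i\mapsto wy_i$, for all
$i$ and all even words $w$ in letters of sort at least $j_i$.

{\it Step 2: finitely many variables.} Evaluation on matrices embeds $M(X)$ in a sum of copies
of $V^{\otimes X}$, where $V=\bigoplus_iM_{d_i}(k)^*$. So the irreducible constituents of
$M(X)$ have at most $\dim V$ rows in each sort. Choose $W$ with $\dim W_s=\dim V$ for all $s$.
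Then a submodule of $M$ is determined by its evaluation at $W$.

Let $R_i$ be the unital algebra of generic $d_i\times d_i$ matrices indexed by a basis of
$\bigoplus_{s\ge j_i}W_s$. Let $\bar Z_i$ be the ring of invariants of these matrices, and
$Z_i$ its even part. We have $M(W)=\bigotimes_iD_i$, where $D_i$ consists of the
noncommutative polynomials in these matrices and in generic matrices $Y_i$ which are
multilinear in $Y_i$. Thus $D_i$ lies in the module $\bar D_i$ of all matrix valued covariants
which are multilinear in $Y_i$. By Hilbert's finiteness theorem $Z_i$ is a finitely generated
algebra and $\bar D_i$ is a finite $Z_i$-module. Hence $\bar M=\bigotimes\bar D_i$ is a finite
module over the Noetherian ring $Z=\bigotimes Z_i$.

Let $c$ be the polynomial of (C) for $d=d_i$, and let $\bar C_i\subset R_i\cap\bar Z_i$ be the
span of its values on $R_i$. Left multiplication by $a$ on $M_d$ has trace $d\,\tr(a)$. Since
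$c$ is alternating in $d^2$ variables, it follows that
$$d\,\tr(a)\,c(x_1,\dots,x_{d^2};\dots)=\sum_{l=1}^{d^2}c(x_1,\dots,ax_l,\dots,x_{d^2};\dots).$$
So $\bar C_i$ is an ideal of $\bar Z_i$. Put $C_i=\bar C_i\cap Z_i$, and let
$C=\bigotimes C_i$, an ideal of $Z$. An element $z\in C_i$ is an even central element of $R_i$,
so multiplication by $z$ on $D_i$ is the operator $y_i\mapsto zy_i$. Therefore
$$C\cdot S_n(W)\subset S_n(W)\qquad\mbox{for all }n.$$

The $Z$-modules $Z\cdot S_n(W)\subset\bar M$ are equal to a fixed module $N$ for $n\ge n_0$.
By the Artin--Rees lemma there is an $e\ge1$ with $N\cap C^e\bar M\subset CN$. Since
$CN=C\cdot S_{n_0}(W)$, we obtain
\begin{equation}\label{ar}
S_n(W)\cap C^e\bar M\subset S_{n_0}(W)\qquad\mbox{for all }n.
\end{equation}

{\it Step 3: smaller matrices.} A primitive quotient of $R_i/C_i^eR_i$ is central simple of
degree at most $d_i$. Suppose the degree were $d_i$. Then some value of $c$ on words would be
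invertible in this quotient. The square of that value lies in $C_i$ and so is nilpotent there,
a contradiction. Thus all primitive quotients satisfy $I_{d_i-1}$. By (B) there is an $f$ such
that the values of $I_{d_i-1}^f$ on $R_i$ lie in $C_i^eR_i$, for every $i$.

The constants cut each word of $R(I_{d_i},j_i,Y_i)$ into $|Y_i|+1$ segments. Let $U_i$ be the
submodule spanned by the elements having a member of $I_{d_i-1}^f$ as one segment, and let
$U=\bigotimes U_i\subset M$. Since $C_i$ is central, $U(W)\subset C^e\bar M$. By (\ref{ar})
and the choice of $W$,
$$S_n\cap U=S_{n_0}\cap U\qquad\mbox{for }n\ge n_0.$$

It remains to show that $M/U$ is Noetherian. It embeds in the direct sum over $i$ of the
modules obtained from $M$ by dividing the $i$-th factor by $U_i$. That factor then becomes a
quotient of a finite sum of tensor powers of $R(I_{d_i-1}^f,j_i,\emptyset)$, and it is zero if
$d_i=1$. So each summand is Noetherian by Lemma \ref{powers} and the induction hypothesis.
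\end{pf}

We now return to ordinary modules.

\begin{prop}\label{noeth}
A finitely generated module $M$ of exponential growth is a quotient of a finite sum of tensor
powers of $L/I$, for some nonzero T-ideal $I$. It is Noetherian.
\end{prop}

\begin{pf}
Let $u$ be one of finitely many generators of $M$, and let $x$ be one of its letters. Consider
the multilinear polynomials $g$ in new letters such that $u$ is killed by the four
substitutions $x\mapsto agb$, where each of $a,b$ is either empty or a further new letter.
These $g$ form a T-ideal. It is nonzero, because in degree $n$ it is the kernel of a linear map
from a space of dimension $n!$ to a space of exponentially bounded dimension. Let $I$ be the
intersection of these finitely many T-ideals. It contains their product, so $I\ne0$. The map
$L^{\otimes m}\to M$ given by each generator factors through $F^{\otimes m}$, where $F=L/I$.

We must show that $F^{\otimes m}$ is Noetherian. By (A) and the Littlewood--Richardson rule its
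irreducible constituents lie in a fixed hook. So its submodules are determined by their
evaluations at a single finite dimensional superspace $W=W_0\oplus W_1$.

Take the list consisting of an even sort $0$ followed by an odd sort $1$. A sorted set $X$ is a
basis of a superspace $kX$. For $S\subset L^{\otimes m}$, let $\tilde S(X)$ be the multilinear
part of $S(kX)\subset(k\langle X\rangle^+)^{\otimes m}$. Sorted substitutions are parity
preserving homomorphisms, so $\tilde S$ is a sorted submodule of
$R(0,0,\emptyset)^{\otimes m}$. Its evaluation at $(W_0,W_1)$ is $S(W)$.

Next, $F(W)$ satisfies an ordinary polynomial identity. Indeed, for each of the $2^n$ ways of
assigning parities to a set $X$ of $n$ letters, $\tilde I(X)$ has codimension $\dim F(X)$ in
$L(X)$. For large $n$ these subspaces have a nonzero element in common, by (A), and this
element is an identity of $F(W)$. So $k\langle W\rangle/I(W)$ is a finitely generated PI
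algebra. By (B) it satisfies the identities $I_d^f$ for some $d$ and $f$.

Let $S_1\subset S_2\subset\cdots$ be submodules of $L^{\otimes m}$ containing the kernel of
$L^{\otimes m}\to F^{\otimes m}$. The images of the $\tilde S_n$ in
$R(I_d^f,0,\emptyset)^{\otimes m}$ stabilize, by Proposition \ref{standard} and Lemma
\ref{powers}. Hence so do the images of the $S_n(W)$ in $F(W)^{\otimes m}$. By the choice of
$W$, the chain stabilizes.
\end{pf}

The Noetherian property does not give type $\FP$ directly, since the kernel of a map from
$L^{\otimes m}$ usually has factorial growth. We use instead the Koszul complex of a module,
which generalizes $Sym^{(p)}_*$. The point is that it is itself a complex of modules.

\bigskip

{\bf Definition 6} A {\it linear forest\/} $\Gamma$ on $X$ is a set of disjoint directed paths
covering $X$. Write $X/\Gamma$ for the set of its paths, and $\det\Gamma$ for the top exterior
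power of the space spanned by its edges. Put
$$\CalK_i(M)(X)=\bigoplus_{\Gamma\mbox{\scriptsize\ with $i$ edges}}M(X/\Gamma)\otimes\det\Gamma.$$
The differential is the alternating sum of the deletions of an edge. A deletion splits a path
$\pi$ into two paths $\pi',\pi''$, and acts on $M$ by the substitution $\pi\mapsto\pi'\pi''$.

A substitution $x\mapsto w_x$ acts on $\CalK_i(M)$ as follows. Replace each edge $x\to x'$ of
$\Gamma$ by the edge from the last letter of $w_x$ to the first letter of $w_{x'}$. This gives
a linear forest $\Gamma'$ on $X'$ with $i$ edges. For each path $x_1\dots x_l$ of $\Gamma$, the
word $w_{x_1}\dots w_{x_l}$ is a concatenation of paths of $\Gamma'$. This defines a
substitution from $X/\Gamma$ to $X'/\Gamma'$, which we apply to $M$. The action commutes with
the deletion of edges.

\bigskip

For the constant module, $\CalK_*(\underline{k})([p])$ is $Sym^{(p)}_*$. In general, let
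$\Tor_i(M)$ denote the left derived functors of the indecomposable quotient of $M$, that is,
its quotient by the images of all nonbijective substitutions. These are modules on which
nonbijective substitutions act by zero. Since $k$ has characteristic zero, $M$ has a minimal
projective resolution, whose $i$-th term is generated by $\Tor_i(M)$. So $M$ is of type $\FP$
if and only if each $\Tor_i(M)$ has finite total dimension.

\begin{prop}\label{koszul}
(a) $H_i(\CalK_*(M))\cong\Tor_i(M)$ as modules.\newline
(b) If $M$ is finitely generated of exponential growth, then so is each $\CalK_i(M)$.
\end{prop}

\begin{pf}
Each $\CalK_i$ is exact and commutes with direct sums. A basis of $\CalK_i(L^{\otimes m})(X)$
consists of the $m$-tuples of words together with a choice of $i$ of their $|X|-m$ internal
gaps. So $\CalK_*(L^{\otimes m})(X)$ is a sum of augmented chain complexes of simplices, and
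has no homology in positive degrees. As $H_0(\CalK_*(M))$ is the indecomposable quotient of
$M$, this proves (a).

Cutting the words at the chosen gaps shows that $\CalK_i(L^{\otimes m})$ is a finite sum of
copies of $L^{\otimes(m+i)}$. So $\CalK_i$ preserves finite generation. It preserves
exponential growth because there are at most $|X|^{2i}$ linear forests on $X$ with $i$ edges.
\end{pf}

\begin{pf}[Proof of Theorem \ref{main} and Corollary \ref{specht}]
Let $M$ be a finitely generated module of exponential growth. By Propositions \ref{noeth} and
\ref{koszul}, $M$ and all $\CalK_i(M)$ are Noetherian. So the subquotient $\Tor_i(M)$ is
finitely generated. Since nonbijective substitutions act on it by zero, it is finite
dimensional. Thus $M$ is of type $\FP$.

Now let $M$ be a finitely generated functor on $\Delta S$ of exponential growth. As a module,
$P_m$ is a finite sum of tensor powers of $L$, one for each nonempty subset of $[m]$. Hence $M$
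is finitely generated as a module, and so it is Noetherian and of type $\FP$ as a module. It is
then Noetherian as a functor on $\Delta S$. Choose a surjection onto $M$ from a finite sum of
functors $P_m$. Its kernel is of type $\FP$ as a module, and in particular is finitely
generated as a functor. Repeating this step gives the required resolution.

The corollary is trivial for $I=0$. For $I\ne0$ it follows from (A) and the isomorphism
$P_m\otimes_{\Delta S}B^{sym}A\cong A^{\otimes(m+1)}$.
\end{pf}

To prove Theorem \ref{sym} we must go beyond exponential growth. Let $\Cyc=L/[L,L]$ be the
module of cyclic words, with projection $\tr:L\to\Cyc$. It is the nonunital form of the functor
$\underline{b}$ which represents cyclic homology (see \cite{AF}). A basis of $\CalK_*(\Cyc)(X)$
consists of the cyclic words together with a proper subset of their gaps. So this complex is a
sum of augmented chain complexes of boundaries of simplices, and $\Tor_i(\Cyc)(X)=0$ unless
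$|X|=i+1$. Thus $\Cyc$ is of type $\FP$.

\begin{theorem}\label{cyc}
Let $Q$ be a finitely generated module of exponential growth, and let $\ell\ge0$. Then every
subquotient of $\Cyc^{\otimes\ell}\otimes Q$ is of type $\FP$.
\end{theorem}

Let $Q^\sharp$ be the sum of copies of $Q$ indexed by $\Sigma_\ell$. For
$q=(q_\tau)\in Q^\sharp$ put
$$\langle c_1,\dots,c_\ell;q\rangle=\sum_{\tau\in\Sigma_\ell}
c_{\tau(1)}\otimes\dots\otimes c_{\tau(\ell)}\otimes q_\tau.$$
This identifies $\Cyc^{\otimes\ell}\otimes Q$ with the $\Sigma_\ell$-coinvariants of
$\Cyc^{\otimes\ell}\otimes Q^\sharp$, where $\Sigma_\ell$ permutes the cyclic factors and the
copies of $Q$. Each element of $\Cyc^{\otimes\ell}\otimes Q$ is a sum of terms
$\langle c;q\rangle$, one for each set of $\ell$ disjoint cyclic words. We call $q$ its
{\it coefficient\/} at the tuple $c=(c_1,\dots,c_\ell)$.

\begin{lemma}\label{sep}
Let $S\subset\Cyc^{\otimes\ell}\otimes Q$ be a submodule, and let $q$ be a coefficient of an
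element of $S$. There is a nonzero T-ideal $I$ such that $S$ contains
$\langle g_1,\dots,g_\ell;q\rangle$ for all $g_i\in\tr(I)$ in disjoint sets of new letters.
\end{lemma}

\begin{pf}
Let $q$ be the coefficient of $u\in S(X)$ at $c$, and let $n=|X|$. Let $Y\subset X$ be the set
of letters of $c$, and let $\sigma y$ be the successor of $y\in Y$ in its cyclic word. Let $E$
be the free algebra on infinitely many letters outside $X$, with augmentation ideal $E^+$. We
work in the evaluation of $S$ at the span of all these letters and $X$.

By Proposition \ref{noeth} there is a nonzero T-ideal $J$ such that substituting an element of
$J$ for a letter kills any element of $Q$ involving that letter. Write $J(E)\subset E$ for the
ideal of its values. For $e=(e_y)\in J(E)^Y$ and $a=\bigotimes a_y\in E^{\otimes Y}$, let
$\Psi_e(a)$ be the result of replacing each $y\in Y$ by $e_ya_y$ in $\langle c;q\rangle$. Put
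$$\mathfrak a=\{a\in E^{\otimes Y}:\ \Psi_e(a)\in S\mbox{ for all }e\}.$$
Since $a_y$ stands between $e_y$ and $e_{\sigma y}$, and $J(E)$ is an ideal, $\mathfrak a$ is a
two-sided ideal.

{\it Step 1: isolating $c$.} Fix $v\in E^+$. For $x\in X$ let $\lambda_x$ and $\rho_x$ be the
substitutions $x\mapsto vx$ and $x\mapsto xv$. These operators commute. Apply
$$\prod_{y\in Y}\ \prod_{x\in X,\ x\ne\sigma y}(\rho_y-\lambda_x)$$
to $u$, and then substitute $y\mapsto e_y$ for all $y\in Y$. A term of $u$ in which some
$y\in Y$ belongs to the factor $Q$ is killed by the last step. A term in which $y$ is followed
in a cyclic word by $x\ne\sigma y$ is killed by $\rho_y-\lambda_x$. Only $\langle c;q\rangle$
is left. So $S$ contains $\Psi_e(P)$, where
$$P=\prod_{y\ne y'}(v_y-v_{y'})\prod_{y\in Y,\ x\notin Y}(v_y-\lambda_x).$$
Here $v_y$ is $v$ placed in the factor $y$, and we have extended $\Psi_e$ to
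$E^{\otimes Y}\otimes k[\lambda_x:x\notin Y]$ by letting $\lambda_x$ act on $q$. The elements
of this larger algebra which every $\Psi_e$ sends into $S$ again form a two-sided ideal.

{\it Step 2: a pure tensor.} Fix also $v'\in E^+$. Take commuting variables $z_{y,\alpha}$ for
$y\in Y$ and $1\le\alpha\le n$. Map the monomial $z_{y,1}^{b_1}\cdots z_{y,n}^{b_n}$ to
$v^{b_1}v'v^{b_2}v'\cdots v'v^{b_n}$ in the factor $y$. For each function
$\alpha:Y\to\{1,\dots,n\}$, let $P_\alpha$ be obtained from $P$ by replacing $v_y$ with
$z_{y,\alpha(y)}$. Every polynomial multiple of $P_\alpha$ maps into the two-sided ideal
generated by $P$.

Consider a point at which, for every $y$, the $n$ coordinates $z_{y,\alpha}$ are distinct. We
can choose the $\alpha(y)$ successively so that the $z_{y,\alpha(y)}$ differ from one another
and from all $\lambda_x$, since at most $n-1$ values are ever excluded. Then $P_\alpha\ne0$ at
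this point. By the Nullstellensatz, some power of
$\prod_y\prod_{\alpha<\beta}(z_{y,\alpha}-z_{y,\beta})$ lies in the ideal generated by the
$P_\alpha$. Hence there is a nonzero noncommutative polynomial $g$ in two variables with
$$\bigotimes_{y\in Y}g(v,v')\in\mathfrak a\qquad\mbox{for all }v,v'\in E^+.$$

{\it Step 3: independent variables.} We use a form of the Dedekind--Mertens lemma. Let
$G=\sum G_i\epsilon^i$ and $H=\sum H_j\epsilon^j$ be polynomials over a ring. Suppose that
$GH=0$ and that each $G_i$ commutes with each $H_j$. Multiplying $\sum_iG_iH_{j-i}=0$ on the
right by $G_0^j$ shows, by induction on $j$, that $G_0^{j+1}H_j=0$. After a translation of
$\epsilon$, we get $G(\epsilon_0)^NH=0$ for every scalar $\epsilon_0$ and every $N>\deg H$.

Given elements $t_y,t'_y\in E^+$ for $y\in Y$, choose distinct scalars $\epsilon_y$ and
polynomials $v(\epsilon),v'(\epsilon)$ of degree less than $|Y|$ with $v(\epsilon_y)=t_y$ and
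$v'(\epsilon_y)=t'_y$. By Step 2, $\bigotimes_yg(v(\epsilon),v'(\epsilon))$ is zero in
$(E^{\otimes Y}/\mathfrak a)[\epsilon]$. Apply the preceding observation to each factor in
turn. We obtain $\bigotimes_yg(t_y,t'_y)^N\in\mathfrak a$, with $N$ independent of the $t_y$
and $t'_y$.

So $\mathfrak a$ contains $J'(E)^{\otimes Y}$, where $J'$ is the nonzero T-ideal generated by
$g^N$. We may take $I=(JJ')^n$.
\end{pf}

\begin{pf}[Proof of Theorem \ref{cyc}]
We use induction on $\ell$. The case $\ell=0$ follows from Theorem \ref{main}. It suffices to
show that each submodule $S$ is of type $\FP$.

Let $Q_S\subset Q^\sharp$ be the submodule generated by all coefficients of elements of $S$.
It is $\Sigma_\ell$-stable, and by Theorem \ref{main} it is of type $\FP$. We have
$S\subset S^+$, where $S^+=(\Cyc^{\otimes\ell}\otimes Q_S)_{\Sigma_\ell}$. This is a direct
summand of $\Cyc^{\otimes\ell}\otimes Q_S$, so it is of type $\FP$.

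Finitely many coefficients generate $Q_S$. By Lemma \ref{sep} there is therefore one nonzero
T-ideal $I$ such that $S$ contains the image of $\tr(I)^{\otimes\ell}\otimes Q_S$. Thus
$S^+/S$ is a quotient of $(\Cyc^{\otimes\ell}/\tr(I)^{\otimes\ell})\otimes Q_S$. This module
embeds in a sum of $\ell$ copies of
$$\Cyc^{\otimes(\ell-1)}\otimes\big((\Cyc/\tr(I))\otimes Q_S\big).$$
The last factor is finitely generated, and has exponential growth by (A). By induction $S^+/S$
is of type $\FP$, and hence so is $S$.
\end{pf}

The remaining ingredient is the homology of the commutator subalgebra $L'=[L,L]$. We obtain it
from the chessboard complex, whose simplices are the placements of nonattacking rooks on an
$n\times n$ board. Friedman and Hanlon \cite{FH} computed its reduced homology in
characteristic zero. In dimension $n-s-1$ it is a sum of irreducible representations
$S^\lambda\otimes S^\mu$ of $\Sigma_n\times\Sigma_n$, at most one for each partition $\nu$ of
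$n-s$ which does not contain the $(s+1)\times(s+1)$ square. Here $\lambda$ and $\mu$ are
obtained from $\nu$ and its conjugate by adding a column of length $s$. For fixed $s$ these
partitions lie in a fixed hook, so the dimension is exponentially bounded in $n$.

\begin{prop}\label{comm}
Each $H_s(L')$ is finitely generated and has exponential growth.
\end{prop}

\begin{pf}
Give $B=\Lambda^*L\otimes\mathrm{Sym}^*\Cyc$ the differential $d+\delta$, where $d$ is the
Chevalley--Eilenberg differential and $\delta$ is the derivation induced by $\tr:L\to\Cyc$.
Filter $B$ by the total number of factors. The associated graded complex is the Koszul complex
of the surjection $\tr$, whose homology is $\Lambda^*L'$. So $\Lambda^*L'\to B$ is a
quasi-isomorphism.

Let $|X|=n$. A basis element of $B(X)$ of exterior degree $s$ is a covering of $X$ by $s$
directed paths and some directed cycles. Its edges form a placement of $n-s$ nonattacking
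rooks on the board $X\times X$. The differential adds one edge in all possible ways, either
joining two paths or closing a path.

Twist by the sign representation, that is, regard the letters as odd. A path with $l$ letters
then has parity $l-1$ and a cycle has parity $l$, which are their numbers of edges. Order the
edges along each path or cycle, and rescale each cycle by $(-1)^{l-1}$. This identifies $B(X)$
with the augmented cochain complex of the chessboard complex. (Omitting the cycles gives the
description of $Sym^{(p)}_*$ in \cite{VZ}.) So $H_s(L')$ has exponential growth.

The module $L'$ is of type $\FP$, since $L$ and $\Cyc$ are. Hence so is each $\Lambda^sL'$.
Suppose that the module of boundaries in $\Lambda^{s-1}L'$ is of type $\FP$. Then so is the
module of cycles in $\Lambda^sL'$, and therefore $H_s(L')$ is finitely generated. By Theorem
\ref{main} it is of type $\FP$, and then so is the module of boundaries in $\Lambda^sL'$. The
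result follows by induction on $s$.
\end{pf}

\begin{pf}[Proof of Theorem \ref{sym}]
Filter $\Lambda^*L$ by the number of factors outside $L'$. All brackets lie in $L'$, so the
associated graded complex is $\Lambda^*\Cyc\otimes\Lambda^*L'$, with the differential of
$\Lambda^*L'$. Hence $H_r(L)$ has a finite filtration whose layers are subquotients of the
modules $\Lambda^\ell\Cyc\otimes H_{r-\ell}(L')$, $0\le\ell\le r$. By Proposition \ref{comm}
and Theorem \ref{cyc}, every submodule of $H_r(L)$ is of type $\FP$.
\end{pf}

In low codegrees the generators are easy to name. The module $H_1(L)=\Cyc$ is generated by a
single letter. For $r=2$, the vanishing of $HC_1$ for a free nonunital algebra
\cite[\S3.1]{Loday} says that the cycles in $\Lambda^2L$ are spanned by the elements
$$\theta(a,b,c)=ab\wedge c+bc\wedge a+ca\wedge b.$$
These are cyclically symmetric, and $\theta(a,b,c)-\theta(b,a,c)$ is a boundary. So $H_2(L)$ is
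generated by the linearization of $x^2\wedge x$. The new generators found in \cite{AF} all have
codegree two, and are therefore detected by substitution instances of this one cocycle.

Our arguments give no bound on the degrees of the generators of $H_r(L)$ in general, or on the
degrees of the syzygies in Corollary \ref{specht}. It would be interesting to find such bounds.
We also expect that the growth hypothesis in Theorem \ref{main} is unnecessary.

\begin{conj}
In characteristic zero, every finitely generated contravariant functor on $\Delta S$ is
Noetherian.
\end{conj}

Shchigolev's theorem covers $P_0$, and the first case we cannot treat is $P_1$. The proof of
Lemma \ref{sep} uses the fact that every letter of a cyclic word has a successor, and it breaks
down at the ends of linear words.

\end{document}
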